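\documentclass[a4paper,10pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\abs}[1]{\left\lvert{#1}\right\rvert}
\newcommand{\norm}[1]{\left\|{#1}\right\|}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ss}{\mathbb{S}}
\newcommand{\Chat}{\widehat{\mathbb{C}}}
\newcommand{\e}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\Diff}[1]{\mathrm{Diff}^{#1}_{\omega}(\Ss^2)}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PSL}{PSL}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\title[Periodic groups of area-preserving diffeomorphisms]{A short
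  solution of the Burnside problem for area-preserving diffeomorphisms
  of the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  Hurtado, Kocsard and Rodríguez-Hertz proved that a finitely
  generated group of area-preserving $C^\infty$ diffeomorphisms of
  $\Ss^2$ is finite if it has bounded exponent. We give a short proof
  that uses no ergodic theory and no information about the growth of
  the group. It applies to $C^2$ diffeomorphisms, and to every
  finitely generated periodic group, whether or not its exponent is
  bounded.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Call a group \emph{periodic} when it has no element of infinite order,
and say that it has \emph{bounded exponent} when the orders of its
elements have a common bound. Burnside~\cite{Burnside} asked whether
finite generation forces such a group to be finite. It does for complex
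linear groups, by a theorem of Schur~\cite{Schur}. For abstract groups
it does not, as Golod~\cite{Golod} showed, and bounding the exponent
does not help, by the work of Novikov and Adian~\cite{NovikovAdian}.

Groups acting on compact manifolds are expected to behave like linear
groups in this respect. The following question is credited to Farb and
Ghys (see \cite{Fisher,HKRH}).

\begin{question}
  \label{ques:homeo}
  Can an infinite, finitely generated, periodic group act faithfully
  by homeomorphisms on a compact connected manifold?
\end{question}

Guelman and Liousse \cite{GL14,GL17} ruled out such actions on closed
orientable surfaces of genus at least two, and on the torus when a
probability measure is preserved. Seo~\cite{Seo} treats non-orientable
surfaces and lists the cases that remain open, the sphere among them.
On the sphere, Conejeros~\cite{Conejeros} settled two classes of groups
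of bounded exponent: $2$-groups, and area-preserving groups with an
element of even order.

Let $\omega$ be a smooth area form on $\Ss^2$, and write $\Diff{r}$
for the group of $C^r$ diffeomorphisms preserving it. The main theorem
of Hurtado, Kocsard and Rodríguez-Hertz~\cite{HKRH} says that finitely
generated subgroups of $\Diff\infty$ of bounded exponent are finite.
Our purpose is to give a simpler proof of that theorem. The argument
yields a stronger statement, of which we know no earlier proof.

\begin{theorem}
  \label{thm:main}
  Every finitely generated periodic subgroup of $\Diff2$ is finite.
\end{theorem}

\subsection{Outline of the paper}
\label{sec:outline}

The overall plan is that of \cite{HKRH}. One shows that derivatives
grow sub-exponentially in the group $G$, constructs almost invariant
metrics, uniformizes them, and applies Schur's theorem to a limiting
group of Möbius transformations. Three changes make the proof short.

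In \S\ref{sec:derivatives} we control the derivatives by a direct
argument. In \cite{HKRH} this is done by embedding a skew product in a
$4$-manifold, constructing a hyperbolic invariant measure and applying
Katok's closing lemma~\cite{Katok}. However, an element of infinite
order is all that is needed, and we produce one using Taylor's formula
and the intermediate value theorem.

In \S\ref{sec:metrics} we construct the metrics. In \cite{HKRH} they
are weighted \emph{sums} over $G$. To make the sums converge, the
authors prove that $G$ itself has sub-exponential growth, using the
bound on the exponent and the Cartwright--Littlewood theorem. They also
estimate derivatives of all orders. We take a weighted \emph{maximum}
instead, and neither step is required.

In \S\ref{sec:limit} we pass to the limit. In \cite{HKRH} the
uniformizing maps are normalized at fixed points of generators, which
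leads to a study of the ways in which fixed points can collide. We
normalize by the invariant area, and compactness follows in a few
lines.

We use no lemma of \cite{HKRH}. Beyond standard background, the proof
relies only on four classical theorems, which are stated in
\S\ref{sec:preliminaries} and are all used in \cite{HKRH} as well. Our
comparisons refer to the arXiv version of that paper.

\subsection{Sources of the ideas}
\label{sec:sources}

The closest precedent for \S\ref{sec:derivatives} is the finite
information closing lemma of Avila, Fayad, Le Calvez, Xu and
Zhang~\cite{AFLXZ}, which obtains a hyperbolic periodic point of a
single area-preserving map from growth of its derivative. The count in
Lemma~\ref{lem:segments} is Pliss's~\cite{Pliss}. Rescaling along an
orbit segment is familiar from Pesin theory and from Liao's shadowing
lemma (see \cite{Gan}), and following paths across rectangles is the
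usual argument for topological horseshoes~\cite{KennedyYorke}.

In \S\ref{sec:metrics} the maximum is the norm of Rota and
Strang~\cite{RotaStrang}, and we turn it into a Riemannian metric by a
form of the Binet--Legendre construction~\cite{MatveevTroyanov}. For
almost invariant metrics of a single linear cocycle, see Bochi and
Navas~\cite{BochiNavas}. Normalizing a conformal map by a measure is in
the spirit of Hersch~\cite{Hersch}, and the way we exclude degeneration
in \S\ref{sec:limit} is modelled on Furstenberg's lemma about measures
on projective space~\cite{Furstenberg}.

\section{Preliminaries}
\label{sec:preliminaries}

\subsection{Word length and derivatives}

Throughout, $G<\Diff2$ is generated by a finite set $S=S^{-1}$, and
$\abs{g}_S$ is the word length of $g\in G$. We orient $\Ss^2$ by
$\omega$ and fix a smooth Riemannian metric with area form $\omega$.
The length of a tangent vector $v$ is $\abs{v}$, and $\norm{Dg}$ is the
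maximum of $\abs{Dg(v)}$ over all unit vectors. The numbers
\[
  L_n:=\max\{\norm{Dg} : \abs{g}_S\le n\}\ge1
\]
satisfy $L_{n+n'}\le L_nL_{n'}$. Hence the limit
\begin{equation}
  \label{eq:lambda}
  \lambda:=\lim_{n\to\infty}\frac{\log L_n}{n}
  =\inf_{n\ge1}\frac{\log L_n}{n}
\end{equation}
exists and is non-negative.

\begin{definition}
  The group $G$ has \emph{sub-exponential growth of derivatives} if
  $\lambda=0$.
\end{definition}

\subsection{Four classical theorems}

We equip the Riemann sphere $\Chat=\C\cup\{\infty\}$ with the spherical
distance and identify its Möbius group with $\PSL_2(\C)$. An
orientation-preserving $C^1$ diffeomorphism of $\Chat$ is
\emph{$K$-quasiconformal} if, at each point, the ratio of the larger to
the smaller singular value of its derivative is at most $K$.

\begin{theorem}[Uniformization; see {\cite[Chapter 10]{Donaldson}}]
  \label{thm:uniformization}
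  For every smooth Riemannian metric $m$ on $\Ss^2$ there is an
  orientation-preserving conformal diffeomorphism $(\Ss^2,m)\to\Chat$.
\end{theorem}

\begin{theorem}[{See \cite[Chapter I, \S5 and Chapter II, \S5]{LehtoVirtanen}}]
  \label{thm:qc}
  If $u_n\colon\Chat\to\Chat$ is $K_n$-quasiconformal and fixes $0$,
  $1$ and $\infty$, and $K_n\to1$, then $u_n\to\id$ uniformly.
\end{theorem}

\begin{theorem}[Newman~\cite{Newman}]
  \label{thm:newman}
  For each $k\ge2$ there is $c>0$ such that every homeomorphism of
  $\Chat$ of order $k$ moves some point a distance at least $c$.
\end{theorem}

\begin{theorem}[Schur~\cite{Schur}]
  \label{thm:schur}
  Finitely generated periodic subgroups of $\GL_d(\C)$ are finite.
\end{theorem}

The last statement also holds for $\PSL_2(\C)$, which the adjoint
representation embeds in $\GL_3(\C)$.

\section{Sub-exponential growth of derivatives}
\label{sec:derivatives}

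This section is devoted to the following fact.

\begin{proposition}
  \label{prop:growth}
  If $\lambda>0$, then $G$ contains an element of infinite order.
\end{proposition}

We shall find a word along which some tangent vector is expanded at a
steady rate and returns close to its initial position and direction.
Around its orbit we place a cycle of thin rectangles, each stretched
across the next. No word of finite order can act in this way.

Assume that $\lambda>0$. By \eqref{eq:lambda} we can fix an integer
$R\ge1$ with $\lambda R\ge\frac{35}{36}\log L_R$. Put
\[
  T:=\{g\in G:\abs{g}_S\le R\},\qquad L:=L_R>1 .
\]
A \emph{segment} of length $\ell\ge1$ consists of elements
$g_0,\dots,g_{\ell-1}\in T$, unit tangent vectors $v_0,\dots,v_\ell$
and positive numbers $a_0,\dots,a_{\ell-1}$ such that
\[
  Dg_j(v_j)=a_jv_{j+1}\qquad(0\le j<\ell).
\]
Since $T=T^{-1}$, we have $L^{-1}\le a_j\le L$. We write
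$t_j:=\min\{j,\ell-j\}$ for the distance from $j$ to the nearer end.

\begin{lemma}
  \label{lem:segments}
  There are segments, with $v_\ell$ arbitrarily close to $v_0$ in the
  unit tangent bundle, for which one can write
  \begin{equation}
    \label{eq:steady}
    a_j=\kappa\,\frac{e_{j+1}}{e_j},\quad\text{where}\quad
    L^{11/12}\le\kappa\le L
    \quad\text{and}\quad
    L^{-t_j/12}\le e_j\le L^{t_j/12}.
  \end{equation}
\end{lemma}

\begin{proof}
  For every $n$, \eqref{eq:lambda} gives
  $L_{nR}\ge e^{\lambda nR}\ge L^{35n/36}$. So there is a segment of
  length $n$ with $a_0\cdots a_{n-1}\ge L^{35n/36}$. The numbers
  \[
    \psi_j:=\log_L(a_0\cdots a_{j-1})-\tfrac{11}{12}\,j
    \qquad(0\le j\le n)
  \]
  satisfy $\psi_0=0$, $\psi_n\ge n/18$ and $\psi_{j+1}-\psi_j\le1/12$.

  As $j$ runs from $0$ to $n$, the quantity $\max_{i\le j}\psi_i$ gains
  at least $n/18$, in steps of at most $1/12$. It therefore increases
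  at least $2n/3$ times, so $\psi_j=\max_{i\le j}\psi_i$ for at least
  $2n/3$ indices $j$. The same count applied to $\min_{i\ge j}\psi_i$
  shows that $\psi_j=\min_{i\ge j}\psi_i$ for at least $2n/3$ indices.
  Thus at least $n/3-1$ indices have both properties. The unit tangent
  bundle is compact, so for large $n$ the vectors $v_j$ at two of these
  indices are as close as we wish.

  Keep only the part of the segment between these two indices. Renumber
  it from $0$ to $\ell$ and define $\psi_j$ for it by the same formula.
  Then $0=\psi_0\le\psi_j\le\psi_\ell$, and hence
  \[
    0\le\psi_j\le\frac{j}{12},\qquad
    0\le\psi_\ell-\psi_j\le\frac{\ell-j}{12}
    \qquad(0\le j\le\ell).
  \]
  Set $\kappa:=(a_0\cdots a_{\ell-1})^{1/\ell}$ and
  $e_j:=a_0\cdots a_{j-1}\,\kappa^{-j}$. Then
  $a_j=\kappa e_{j+1}/e_j$, and
  $\log_L\kappa=\frac{11}{12}+\psi_\ell/\ell$ lies in
  $[\frac{11}{12},1]$. Finally,
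  \[
    \log_Le_j=\psi_j-\frac{j}{\ell}\,\psi_\ell
    =\frac{\ell-j}{\ell}\,\psi_\ell-(\psi_\ell-\psi_j).
  \]
  The first expression is a difference of two numbers in $[0,j/12]$,
  and the second is a difference of two numbers in $[0,(\ell-j)/12]$.
  So $\abs{\log_Le_j}\le t_j/12$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:growth}]
  In this proof the constants in $O(\cdot)$ depend only on $T$ and the
  metric. In particular, they do not depend on the segment.

  \smallskip\noindent\emph{Charts.}
  Complete each unit vector $v$ to a positive orthonormal basis
  $(v,v^\perp)$, and let $\varphi_v(x,y):=\exp(xv+yv^\perp)$. This is a
  chart on a disc about $0\in\R^2$ whose radius does not depend on $v$.
  Suppose that $g\in T$ and $Dg(v)=av'$, with $v'$ a unit vector and
  $a>0$. Since $g$ is $C^2$ and preserves $\omega$, Taylor's formula
  gives
  \begin{equation}
    \label{eq:taylor}
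    \varphi_{v'}^{-1}g\,\varphi_v(x,y)
    =\big(ax+by,\ a^{-1}y\big)+O(x^2+y^2),\qquad\abs{b}\le L.
  \end{equation}
  By compactness, this holds on a disc $\Delta$ about $0$ that is
  independent of $g$ and $v$. We take the radius of $\Delta$ to be less
  than half that of the charts.

  \smallskip\noindent\emph{Rectangles.}
  Let $\delta\in(0,1)$ be small. Take a segment from
  Lemma~\ref{lem:segments} with $v_\ell$ so close to $v_0$ that
  $\varphi_{v_0}^{-1}\varphi_{v_\ell}$ is defined on $\Delta$ and moves
  its points by at most $\delta^4$. Put
  \[
    r_j:=\delta L^{-t_j/4},\qquad
    p_j:=e_j\,r_j^2,\qquad q_j:=e_j^{-1}r_j^3 .
  \]
  Then $p_0=p_\ell=\delta^2$ and $q_0=q_\ell=\delta^3$. By
  \eqref{eq:steady},
  \begin{equation}
    \label{eq:shape}
    p_j\le\delta^2,\qquad
    \frac{q_j}{p_j}=e_j^{-2}r_j\le\delta,\qquad
    \frac{p_j^2}{q_j}=e_j^3\,r_j\le\delta .
  \end{equation}
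  Since $L^{-1/4}\le r_j/r_{j+1}\le L^{1/4}$, we also have
  \begin{equation}
    \label{eq:rates}
    \begin{aligned}
      \alpha_j&:=\frac{a_jp_j}{p_{j+1}}
      =\kappa\Big(\frac{r_j}{r_{j+1}}\Big)^2\in[L^{5/12},L^{3/2}],\\
      \beta_j&:=\frac{q_j}{a_jq_{j+1}}
      =\kappa^{-1}\Big(\frac{r_j}{r_{j+1}}\Big)^3\in(0,L^{-1/6}].
    \end{aligned}
  \end{equation}
  In particular, $p_j/p_{j+1}$ and $q_j/q_{j+1}$ are $O(1)$.

  Define charts $\Phi_j(x,y):=\varphi_{v_j}(p_jx,q_jy)$ for
  $0\le j<\ell$, and close the cycle by setting $\Phi_\ell:=\Phi_0$.
  For small $\delta$, the maps $F_j:=\Phi_{j+1}^{-1}g_j\Phi_j$ are
  defined on the square $Q:=[-1,1]^2$. We claim that
  \begin{equation}
    \label{eq:linear}
    F_j(x,y)=(\alpha_jx,\ \beta_jy)+O(\delta)
    \qquad\big((x,y)\in Q,\ 0\le j<\ell\big).
  \end{equation}
  Indeed, \eqref{eq:taylor} and \eqref{eq:shape} give
  \[
    \varphi_{v_{j+1}}^{-1}g_j\Phi_j(x,y)
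    =\big(a_jp_jx+O(\delta p_j),\ a_j^{-1}q_jy+O(\delta q_j)\big),
  \]
  and it remains to divide the two coordinates by $p_{j+1}$ and
  $q_{j+1}$. When $j=\ell-1$ we must first apply
  $\varphi_{v_0}^{-1}\varphi_{v_\ell}$. This adds an error of at most
  $\delta^4$ before the division by $\delta^2$ and $\delta^3$, and so
  of at most $\delta$ after it. The claim follows.

  \smallskip\noindent\emph{Crossing.}
  By \eqref{eq:rates} and \eqref{eq:linear}, if $\delta$ was chosen
  small enough, then each $F_j$ sends $Q$ into the strip $\{\abs{y}<1\}$,
  the left side of $Q$ into $\{x<-1\}$, and the right side into
  $\{x>1\}$. Call a path in $Q$ from the left side to the right side a
  \emph{crossing}. By the intermediate value theorem, the image of any
  crossing under $F_j$ has a subpath that is a crossing contained in
  $\{\abs{y}<1\}$.

  Let $w:=g_{\ell-1}\cdots g_0$ and $k\ge1$. Start with the top side of
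  $Q$, which is a crossing. Apply $F_0,\dots,F_{\ell-1}$ in turn,
  passing to such a subpath each time, and go around the cycle $k$
  times. We obtain a point $z$ on the top side and a point
  $z'\in Q\cap\{\abs{y}<1\}$ with $w^k(\Phi_0(z))=\Phi_0(z')$. Since
  $z\ne z'$ and $\Phi_0$ is injective, $w^k\ne\id$. Thus $w$ has
  infinite order.
\end{proof}

\section{Approximation by Möbius groups}
\label{sec:mobius}

Theorem~\ref{thm:main} will follow from Proposition~\ref{prop:growth}
and the next statement, in which $G$ need not be periodic.

\begin{proposition}
  \label{prop:limit}
  If $G$ has sub-exponential growth of derivatives, then there are
  diffeomorphisms $h_n\colon\Ss^2\to\Chat$ and a homomorphism
  $\rho\colon G\to\PSL_2(\C)$ such that $h_ngh_n^{-1}\to\rho(g)$
  uniformly, for each $g\in G$.
\end{proposition}

The maps $h_n$ will uniformize metrics for which the generators are
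nearly isometries, so we begin with these metrics.

\subsection{Almost invariant metrics}
\label{sec:metrics}

\begin{lemma}
  \label{lem:metrics}
  Suppose that $G$ has sub-exponential growth of derivatives. For every
  $K>1$ there is a smooth Riemannian metric $m$ on $\Ss^2$ such that
  $K^{-1}m\le s^*m\le Km$ for all $s\in S$.
\end{lemma}

\begin{proof}
  Choose $\e>0$ with $e^{4\e}<K$. For a tangent vector $v$, let
  \[
    N(v):=\max_{g\in G}\ e^{-\e\abs{g}_S}\abs{Dg(v)} .
  \]
  All but finitely many $g$ satisfy $e^{-\e\abs{g}_S}\norm{Dg}<1$, and
  these can be omitted because the identity contributes $\abs{v}$.
  Hence $N$ is continuous and is a norm on each tangent plane. For
  $s\in S$, the inequality $\abs{gs}_S\le\abs{g}_S+1$ gives
  $N(Ds(v))\le e^\e N(v)$.

  Let $B_z\subset T_z\Ss^2$ be the unit ball of $N$, and let $\dd v$ be
  the Lebesgue measure on $T_z\Ss^2$ determined by $\omega$. The
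  formula
  \[
    m_z(u,u):=\int_{B_z}\omega(u,v)^2\dd v
  \]
  defines a continuous Riemannian metric. Since $s^{-1}\in S$, the
  preimage of $B_{s(z)}$ under $Ds$ lies in $e^\e B_z$. As $Ds$
  preserves $\omega$, a change of variables gives
  \[
    (s^*m)_z(u,u)=\int_{(Ds)^{-1}B_{s(z)}}\omega(u,v)^2\dd v
    \le\int_{e^\e B_z}\omega(u,v)^2\dd v=e^{4\e}\,m_z(u,u).
  \]
  Any smooth metric sufficiently $C^0$-close to this one satisfies
  $s^*m\le Km$ for all $s\in S$. The lower bound is the upper bound for
  $s^{-1}$.
\end{proof}

\subsection{Passing to the limit}
\label{sec:limit}

\begin{proof}[Proof of Proposition~\ref{prop:limit}]
  Let $m_n$ be given by Lemma~\ref{lem:metrics} with $K=1+1/n$, and let
  $h_n\colon(\Ss^2,m_n)\to\Chat$ be given by
  Theorem~\ref{thm:uniformization}. For $s\in S$ the map $h_nsh_n^{-1}$
  is $(1+1/n)$-quasiconformal. It preserves the probability measure
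  $\mu_n$ obtained by pushing the normalized area forward by $h_n$.
  This measure has no atoms and is positive on non-empty open sets.

  We are free to compose $h_n$ with a map $z\mapsto cz+d$. Let $r$ be
  the infimum of the radii of closed Euclidean discs in $\C$ of
  $\mu_n$-measure greater than $1/2$. Since $\mu_n$ has no atoms,
  $0<r<\infty$. Choose such a disc of radius less than $2r$, and
  normalize $h_n$ so that it becomes the unit disc. Now every Euclidean
  disc of radius $1/2$ has measure at most $1/2$, and so does the
  complement of the closed unit disc. Consequently,
  \begin{equation}
    \label{eq:spread}
    \text{each point of $\Chat$ lies in an open disc $U$ with
      $\mu_n(U)\le\tfrac12$ for all $n$.}
  \end{equation}

  Fix $s\in S$ and put $f_n:=h_nsh_n^{-1}$. Write $f_n=A_nu_n$, where
  $A_n$ is the Möbius transformation that agrees with $f_n$ at $0$, $1$
  and $\infty$. By Theorem~\ref{thm:qc}, $u_n\to\id$ uniformly. We
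  claim that $(A_n)$ is relatively compact in $\PSL_2(\C)$.

  Suppose it is not. By the singular value decomposition, $A_n$ is a
  dilation $z\mapsto\tau_nz$, with $\tau_n\ge1$, composed on both sides
  with rotations of the sphere. Along a subsequence, $\tau_n\to\infty$
  and the rotations converge. So there are points $a,b\in\Chat$,
  possibly equal, such that $A_n\to b$ uniformly on compact subsets of
  $\Chat\setminus\{a\}$. The same is then true of $f_n$.

  We can find an open disc $U\ni b$ and a compact set $X\not\ni a$ with
  $\mu_n(X)\ge\mu_n(U)$ for all $n$. If $a\ne b$, take $U$ small and
  $X=\overline U$. If $a=b$, take $U$ from \eqref{eq:spread} and
  $X=\Chat\setminus U$. For large $n$ in our subsequence, $f_n(X)$ is a
  compact subset of $U$, so $U\setminus f_n(X)$ is open and non-empty.
  Therefore
  \[
    \mu_n(X)=\mu_n(f_n(X))<\mu_n(U).
  \]
  This contradiction proves the claim.

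  Since $S$ is finite, we may pass to a subsequence along which
  $h_nsh_n^{-1}$ converges uniformly to a Möbius transformation for
  every $s\in S$. Composition is continuous for uniform convergence.
  Hence $h_ngh_n^{-1}$ converges uniformly to a Möbius transformation
  $\rho(g)$ for every $g\in G$, and $\rho$ is a homomorphism.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  Let $G$ be periodic. By Proposition~\ref{prop:growth} it has
  sub-exponential growth of derivatives, so
  Proposition~\ref{prop:limit} provides $h_n$ and $\rho$. If $g\in G$
  has order $k\ge2$, then so does every $h_ngh_n^{-1}$. By
  Theorem~\ref{thm:newman} these maps cannot converge uniformly to the
  identity, so $\rho(g)\ne\id$. Thus $\rho$ embeds $G$ in $\PSL_2(\C)$,
  and $G$ is finite by Theorem~\ref{thm:schur}.
\end{proof}

\end{document}
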